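# The zero-point oscillation conjecture for the Levy–Lieb functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the semiclassical limit $h\to0$, the Hohenberg–Kohn (Levy–Lieb) functional converges to multi-marginal optimal transport with Coulomb cost. Gori-Giorgi, Vignale and Seidl conjectured that the next term is the zero-point energy of harmonic oscillations around the optimal configurations. This had been proved only for two electrons on the line, under additional assumptions on the density. We prove it for every number of particles, every dimension and every density of finite kinetic energy, for bosons or fermions in pure or mixed states. Nothing is assumed about the optimal plans or the Kantorovich potential. We also obtain a selection principle for optimal plans and the limiting law of the momenta. Finally, we show that the conjectured remainder $O(h^{3/2})$ is false in general, even for a smooth two-electron density in $\mathbb R^3$.

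## 1. Introduction

Let $\rho$ be a probability density on $\mathbb R^d$, let $N\ge2$ and $n=dN$, and write $X=(x_1,\dots,x_N)\in\mathbb R^n$. Let $\Pi(\rho)$ be the set of probability measures on $\mathbb R^n$ whose $N$ marginals equal $\rho$. Put
$$c(X)=\sum_{i<j}w(x_i-x_j),$$
the main case being $w(x)=1/|x|$. The Levy–Lieb functional is
$$F_h(\rho)=\inf_{|\Psi|^2\in\Pi(\rho)}E_h(\Psi),\qquad E_h(\Psi)=\int\frac{h^2}{2}|\nabla\Psi|^2+c\,|\Psi|^2 .$$
Its classical counterpart [3, 6, 15] is the transport problem
$$F_0(\rho)=\min_{\gamma\in\Pi(\rho)}\int c\,d\gamma .$$

The transport problem has a semiconcave Kantorovich potential $u$. The matrix
$$H(X)=D^2c(X)-\operatorname{diag}\big(D^2u(x_1),\dots,D^2u(x_N)\big)$$
is defined and positive semidefinite almost everywhere with respect to every optimal plan (see §2). Set
$$\Omega=\sqrt H,\qquad \Phi(\gamma)=\frac12\int\operatorname{tr}\Omega\,d\gamma,\qquad F_{\rm ZPO}(\rho)=\inf_{\gamma\text{ optimal}}\Phi(\gamma).$$

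The *zero-point oscillation conjecture* goes back to Seidl [15] and is due in general to Gori-Giorgi, Vignale and Seidl [8]. In the formulation of Colombo, Di Marino and Stra [5], it says that
$$F_h(\rho)=F_0(\rho)+h\,F_{\rm ZPO}(\rho)+o(h).\tag{1.1}$$
The predicted size of the remainder is $O(h^{3/2})$.

### Previous results

- The convergence $F_h\to F_0$ is due to Cotar, Friesecke and Klüppelberg [6, 7], Bindini and De Pascale [1], and Lewin [10].
- Lewin [10] proved $F_h\le F_0+C_\rho h$ for mixed states, with a non-sharp constant.
- Colombo, Di Marino and Stra [5] proved the lower bound in (1.1) when $c-\sum_i u(x_i)$ is $C^2$ near its zero set. They proved the upper bound for $d=1$, $N=2$ and positive $C^1$ densities with $u''\in L^\infty$, which is essentially a heavy-tail condition. They asked for a proof for every density and in every dimension, and pointed out that antisymmetry is a further difficulty when $d\ge2$.

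The upper bound in [5] relies on regular optimal maps, and these are not available in general. Pass [14] showed that optimal plans can be non-unique and can have support of dimension greater than $d$. A recent preprint [13] gives a smooth density with no optimal map at all. The analogous expansion for entropic regularization in [12] also assumes a regular contact set.

### Results

We assume throughout that $\sqrt\rho\in H^1(\mathbb R^d)$, which is necessary for $F_h(\rho)<\infty$. The interaction is assumed to satisfy:

**(W)** The function $w\ge0$ is even and $C^2$ away from $0$. It is bounded, together with its first two derivatives, outside every neighbourhood of $0$. Moreover $w(x)\to w(0)=+\infty$ as $x\to0$.

This includes the Coulomb, Yukawa and Riesz ($|x|^{-s}$, $s>0$) interactions.

To treat all statistics at once, fix a unitary representation $U$ of $S_N$ on a separable Hilbert space $\mathfrak h\neq\{0\}$. Call $\Psi\in H^1(\mathbb R^n;\mathfrak h)$ *admissible* if $|\Psi|^2\in\Pi(\rho)$ and $\Psi(\pi X)=U(\pi)\Psi(X)$ for all $\pi\in S_N$. The infimum defining $F_h$ runs over admissible $\Psi$. This covers bosons, spinless fermions, electrons with spin, and any fixed total spin. Replacing $\mathfrak h$ by $\mathfrak h\otimes\ell^2$ gives mixed states.

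**Theorem 1.** *For all $d\ge1$, $N\ge2$, $w$ satisfying (W), $\sqrt\rho\in H^1$, and every statistics,*
$$F_h(\rho)=F_0(\rho)+h\,F_{\rm ZPO}(\rho)+o(h)\qquad(h\to0).$$
*The infimum defining $F_{\rm ZPO}(\rho)$ is finite and attained.*

Propositions 3.1 and 5.1 give the stronger statement of $\Gamma$-convergence. They also describe the minimizing states.

**Theorem 2.** *In the same setting, let $\Psi_h$ be admissible with $E_h(\Psi_h)=F_h(\rho)+o(h)$.*

*(a) The correction is shared equally between kinetic and potential energy:*
$$\frac{h^2}2\int|\nabla\Psi_h|^2=\frac h2F_{\rm ZPO}+o(h),\qquad \int c\,|\Psi_h|^2=F_0+\frac h2F_{\rm ZPO}+o(h).$$

*(b) Every weak limit point $\gamma$ of $|\Psi_h|^2$ minimizes $\Phi$ among optimal plans.*

*(c) Along a sequence with $|\Psi_h|^2\to\gamma$, for all $\xi\in\mathbb R^n$ and all bounded Lipschitz $f$,*
$$\int f(X)\,\langle\Psi_h(X),\Psi_h(X+\sqrt h\,\xi)\rangle\,dX\longrightarrow\int f\,e^{-\xi\cdot\Omega\xi/4}\,d\gamma .$$

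With coupling constant $\lambda=h^{-2}$, part (a) is the expansion $W_\lambda=W_\infty+W'_\infty\lambda^{-1/2}+o(\lambda^{-1/2})$ of the adiabatic connection predicted in [8], with $W'_\infty=F_{\rm ZPO}/2$. Part (c) says that, given the configuration $X$, the rescaled momentum $-i\sqrt h\,\nabla$ is asymptotically Gaussian with covariance $\Omega(X)/2$.

The predicted remainder, in contrast, does not hold in general.

**Theorem 3.** *Let $N=2$, $w(x)=1/|x|$ and $d\ge1$. There is a radial density with $\sqrt\rho\in C_c^\infty(\mathbb R^d)$ such that, for every statistics,*
$$\liminf_{h\to0}\ h^{-4/3}\big(F_h-F_0-hF_{\rm ZPO}\big)>0 .$$

This density consists of two separated shells. We do not determine which additional hypotheses restore the remainder $O(h^{3/2})$, and we claim no rate in Theorem 1.

### Method

The main difficulty is to build trial states whose density is *exactly* $\rho$. As in [5, 8], we start by adding oscillator noise to an optimal plan, which changes the marginals. There are then three new steps.

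1. Each particle separately accepts or rejects its part of the noise by the Metropolis rule [11]. This restores the marginals exactly and changes the measure by $o(1)$ in total variation.
2. We apply the marginal-preserving smoothing of Bindini and De Pascale [1], whose potential energy cost was estimated by Lewin [10]. We show that its kinetic energy is stable under total variation errors, so the sharp constant survives.
3. We insert nodes on a fixed family of hyperplanes without changing the marginals. This handles every statistics.

The lower bound combines the localization method for the harmonic approximation [16] with Egorov's theorem, which is usable because the marginals are fixed.

**Notation.** Weak convergence is tested against bounded continuous functions; $\Pi(\rho)$ is weakly compact. For $0\le p\in W^{1,1}$, the Fisher information is $I(p)=\int|\nabla\log p|^2p$, where $\nabla\log p=0$ on $\{p=0\}$. It is finite exactly when $\sqrt p\in H^1$, and then equals $4\|\nabla\sqrt p\|_2^2$. It is convex, homogeneous of degree one, and does not increase under convolution with a probability measure. Probability densities satisfy $\|\nabla p\|_1\le\sqrt{I(p)}$.

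## 2. The classical problem

The following lemma is essentially contained in [2, 4]. We include a proof under (W).

**Lemma 2.1.** *There are a bounded, Lipschitz, semiconcave function $u$ and a symmetric function $\tilde c\in C_b^2(\mathbb R^n)$ with $\tilde c\le c$ such that*
$$V(X):=\tilde c(X)-\sum_iu(x_i)\ge0,\qquad N\int u\rho=F_0(\rho),$$
*and $\tilde c=c$ within a fixed positive distance of $\{V=0\}$. A plan $\gamma\in\Pi(\rho)$ is optimal if and only if it is supported in $\{V=0\}$.*

*Proof.* Choose $r>0$ with $\sup_x\rho(B(x,r))<N^{-3}$, and put $M=N\binom N2\sup_{|x|\ge r}w$. Let $\theta$ be smooth, nondecreasing and eventually constant, with $\theta(t)\le t$ and with equality for $t\le M+1$. Define $\tilde c$ using $\theta\circ w$ in place of $w$.

By Kellerer's duality theorem [9], there are real-valued $u_i\in L^1(\rho)$ such that $\sum u_i(x_i)\le\tilde c$ everywhere and $\sum\int u_i\rho=\min_{\Pi(\rho)}\int\tilde c\,d\gamma$. Replace each $u_i$ in turn by the infimum of $\tilde c-\sum_{j\ne i}u_j$ over the other variables. The new functions are still maximizers. They are bounded, Lipschitz and semiconcave because $\tilde c\in C_b^2$. Let $u$ be their average. Then $V\ge0$, and $V=0$ on the support of a $\tilde c$-optimal plan $\gamma$.

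Let $V(X^1)=0$. Choose $X^2,\dots,X^N\in\operatorname{spt}\gamma$ successively, so that particles belonging to different configurations are at distance at least $r$. This is possible because the excluded set always has $\gamma$-measure less than one. With $Y^i=(x_i^1,\dots,x_i^N)$,
$$\tilde c(X^1)\le\sum_k\tilde c(X^k)=\sum_{i,k}u(x_i^k)\le\sum_i\tilde c(Y^i)\le M .$$
Since $\tilde c$ is Lipschitz, we have $\tilde c<M+1$, and hence $\tilde c=c$, within a fixed distance of $\{V=0\}$. The two transport problems therefore have the same value, and the remaining claims follow. ∎

By Alexandrov's theorem [17, Theorem 14.25], $u$ has a second-order Taylor expansion at every point of a Borel set $\mathcal A$ of full Lebesgue measure, and $D^2u$ is the approximate differential of $\nabla u$. Every plan in $\Pi(\rho)$ is concentrated on $\mathcal A^N$. At points of $\mathcal A^N\cap\{V=0\}$ we have $\nabla V=0$ and $D^2V=H\ge0$.

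For an optimal plan $\gamma$, the identity $\nabla u(x_1)=\nabla_{x_1}c(X)$ holds $\gamma$-a.e. It determines $\nabla u$, and hence $D^2u$, $\rho$-a.e. So $\Phi$ does not depend on the choice of $u$.

**Finiteness of $\Phi$.** For a unit vector $e$,
$$\int\rho\,\frac{2u-u(\cdot+te)-u(\cdot-te)}{t^2}=\int\frac{\rho(\cdot+te)-\rho}{t}\,\frac{u(\cdot+te)-u}{t}\le\|\nabla\rho\|_1\operatorname{Lip}(u).$$
The quotient on the left is bounded below by semiconcavity, so Fatou's lemma bounds $-\int\rho\,\partial_e^2u$. Thus $\int\operatorname{tr}H\,d\gamma<\infty$, and $\Phi(\gamma)<\infty$, for every optimal $\gamma$.

**Regular sets.** Given $\delta\in(0,1/N)$, the theorems of Lusin and Egorov give a compact $K\subset\mathcal A$ with $\rho(K)>1-\delta$ on which $D^2u$ is continuous and the Taylor expansion is uniform. Then
$$V(X+Y)=V(X)+\nabla V(X)\cdot Y+\tfrac12Y\cdot D^2V(X)Y+o(|Y|^2)\tag{2.1}$$
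as $Y\to0$ in $\mathbb R^n$, uniformly for $X\in K^N$. Every plan in $\Pi(\rho)$ gives $K^N$ mass at least $1-N\delta$. We write $\Gamma=K^N\cap\{V=0\}$. This set is compact, and $\Omega$ is continuous on it.

Finally, for admissible $\Psi$,
$$\mathcal E_h(\Psi):=\frac{E_h(\Psi)-F_0}{h}\ \ge\ \int\frac h2|\nabla\Psi|^2+\frac Vh|\Psi|^2,\tag{2.2}$$
with equality if $\Psi$ is supported where $c=\tilde c$.

## 3. The lower bound

**Proposition 3.1.** *Let $\Psi_h$ be admissible, with $|\Psi_h|^2\to\gamma$ and $\mathcal E_h(\Psi_h)\to\mathcal E<\infty$ along a sequence $h\to0$. Then $\gamma$ is optimal and $\mathcal E\ge\Phi(\gamma)$. Moreover, for $\xi\ne0$ and Lipschitz $f$ with $|f|\le1$, the quantity*
$$\eta_h=\Big|\int f\,\langle\Psi_h,\Psi_h(\cdot+\sqrt h\xi)\rangle-\int fe^{-\xi\cdot\Omega\xi/4}d\gamma\Big|$$
*satisfies $\limsup\eta_h^2\le2|\xi|^2(\mathcal E-\Phi(\gamma))$.*

*Proof.* By (2.2), $\int V\,d\gamma=0$, so $\gamma$ is optimal.

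**Step 1: the oscillator.** Let $A\ge0$ be a symmetric matrix, let $y_0\in\mathbb R^n$, and put $\mathfrak a=\nabla+A(y-y_0)$. For compactly supported $\psi\in H^1$, integration by parts gives
$$\|\nabla\psi\|^2+\|A(y-y_0)\psi\|^2=\operatorname{tr}A\,\|\psi\|^2+\|\mathfrak a\psi\|^2 .\tag{3.1}$$
Let $g(t)=\int\langle\psi,\psi(\cdot+t\xi)\rangle$. Then
$$2g'(t)=\int\langle\psi,\partial_\xi\psi(\cdot+t\xi)\rangle-\int\langle\partial_\xi\psi,\psi(\cdot+t\xi)\rangle .$$
Substituting $\partial_\xi=\xi\cdot\mathfrak a-\xi\cdot A(y-y_0)$ gives $|g'+\frac t2(\xi\cdot A\xi)g|\le|\xi|\,\|\psi\|\,\|\mathfrak a\psi\|$. Hence
$$\big|g(1)-e^{-\xi\cdot A\xi/4}\|\psi\|^2\big|\le|\xi|\,\|\psi\|\,\|\mathfrak a\psi\|.\tag{3.2}$$

**Step 2: a local quadratic minorant.** Fix $R\ge1$ and $\delta$, with $K$ and $\Gamma$ as in §2. Extend $\Omega|_\Gamma$ to a bounded continuous function $\bar\Omega$ on $\mathbb R^n$ with positive semidefinite values. Put
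$$S_h=K^N\cap\{V\le h/\delta\},\qquad \mathcal G_h=\{X:\operatorname{dist}(X,S_h)\le R\sqrt h\}.$$
We claim that, for small $h$, every $X\in\mathcal G_h$ admits a $y_0$ such that
$$h^{-1}V(X+\sqrt h\,y)\ge\tfrac12|\bar\Omega(X)(y-y_0)|^2-\delta\qquad\text{for }|y|\le R.\tag{3.3}$$

Suppose this fails along a sequence $X_h=X'_h+\sqrt h\,y_h$, with $X'_h\in S_h$ and $|y_h|\le R$. We may assume that $y_h$ converges and that $X_h'\to X_*\in\Gamma$. By (2.1),
$$h^{-1}V(X'_h+\sqrt h\,y)=a_h+b_h\cdot y+\tfrac12y\cdot H(X_*)y+o(1)$$
locally uniformly in $y$, with $0\le a_h\le1/\delta$. Testing $V\ge0$ at $y=-b_h/|b_h|$ shows that $b_h$ is bounded.

Along a subsequence, $h^{-1}V(X_h+\sqrt h\,\cdot)$ therefore converges locally uniformly to a nonnegative quadratic polynomial with Hessian $\Omega(X_*)^2$. This polynomial has a minimum point $y_0$, and so it dominates $\frac12|\Omega(X_*)(y-y_0)|^2$. Since $\bar\Omega(X_h)\to\Omega(X_*)$, inequality (3.3) holds at $X_h$ for small $h$, a contradiction.

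**Step 3: localization.** Take a real $\varphi\in C_c^\infty(B_1)$ with $\int\varphi^2=1$, and let $\varphi_R=R^{-n/2}\varphi(\cdot/R)$. Define
$$\psi_X(y)=\varphi_R(y)\Psi_h(X+\sqrt h\,y),\qquad m_h(X)=\|\psi_X\|^2,$$
$$\Delta(X)=\int\langle\psi_X,\psi_X(\cdot+\xi)\rangle-e^{-\xi\cdot\bar\Omega(X)\xi/4}m_h(X).$$
The probability densities $m_h$ converge weakly to $\gamma$, and $|\Delta|\le2m_h$. The marginal constraint and Markov's inequality give
$$\int_{\mathcal G_h^c}m_h\le\int_{S_h^c}|\Psi_h|^2\le C\delta,$$
with $C$ independent of $\delta$, $R$ and $h$. Also
$$\int\|\nabla\psi_X\|^2dX=h\|\nabla\Psi_h\|^2+\|\nabla\varphi_R\|^2,$$
because the cross term integrates to zero.

Apply (3.1)–(3.3) to $\psi_X$ for $X\in\mathcal G_h$, and discard the nonnegative local energies at the other $X$. Using (2.2) and Cauchy–Schwarz, we obtain
$$\mathcal E_h(\Psi_h)+\frac C{R^2}+\delta\ \ge\ \frac12\int_{\mathcal G_h}\operatorname{tr}\bar\Omega\;m_h+\frac1{2|\xi|^2}\Big(\int_{\mathcal G_h}|\Delta|\Big)^2 .\tag{3.4}$$

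Since $\gamma(\Gamma)\ge1-N\delta$, for every $M>0$ we have
$$\int_{\mathcal G_h}\operatorname{tr}\bar\Omega\;m_h\ge\int\min(\operatorname{tr}\Omega,M)\,d\gamma-CM\delta-o(1).$$
Put $\kappa_R=\int\varphi_R\,\varphi_R(\cdot+\xi)$, which tends to $1$ as $R\to\infty$. As $f$ is Lipschitz, a change of variables gives
$$\int f\Delta=\kappa_R\int f\,\langle\Psi_h,\Psi_h(\cdot+\sqrt h\xi)\rangle-\int fe^{-\xi\cdot\bar\Omega\xi/4}d\gamma+o(1).$$
Hence $\int_{\mathcal G_h}|\Delta|\ge\eta_h-|1-\kappa_R|-C\delta-o(1)$. Insert these two bounds in (3.4). Letting $h\to0$, then $\delta\to0$, and then $R,M\to\infty$ proves both assertions. ∎

## 4. Smoothing with exact marginals and prescribed nodes

Fix a unit vector $\nu\in\mathbb R^d$ and put
$$\mathcal W_t=\{X:\ |\nu\cdot(x_i-x_j)|\le t\text{ for some }i\ne j\}.$$
The complement of $\mathcal W_0$ consists of $N!$ *chambers*, one for each ordering of the numbers $\nu\cdot x_i$.

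**Lemma 4.1.** *Let $q_1,\dots,q_N$ be probability densities on $\mathbb R^d$ with $J=\sum_iI(q_i)<\infty$. There is a bounded $C^1$ function $k\ge0$ on $\mathbb R^n$, vanishing near $\mathcal W_0$, such that $k\prod_iq_i(x_i)$ has marginals $q_1,\dots,q_N$ and*
$$|\nabla k|^2\le C_NJ\,k .$$

*Proof.* Fix a smooth even $\theta:\mathbb R\to[0,1]$ that equals $0$ on $[-\frac12,\frac12]$ and $1$ outside $[-1,1]$. Set
$$a=\frac1{16N^4\sqrt J},\qquad \Theta(X)=\prod_{i<j}\theta^2\Big(\frac{\nu\cdot(x_i-x_j)}a\Big).$$
Let $E_i$ denote integration of all variables except $x_i$ against $\prod_{j\ne i}q_j$. Under $q_j$, the density of $\nu\cdot x_j$ is at most $\frac12\|\nabla q_j\|_1\le\frac12\sqrt J$. A union bound therefore gives, for every $x_i$,
$$E_i[1-\Theta]\le N^2a\sqrt J=\frac1{16N^2}.$$

Consider the Banach space of tuples $g=(g_1,\dots,g_N)$ of bounded Borel functions with a common mean $\bar g=\int g_iq_i$, equipped with the supremum norm. Define
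$$Lg(X)=\sum_ig_i(x_i)-(N-1)\bar g,\qquad (Mg)_i=E_i[(1-\Theta)Lg].$$
Then $E_i[Lg]=g_i$, $|Lg|\le2N\|g\|$ and $L\mathbf 1=1$. The operator $M$ preserves the space and has norm at most $1/(8N)$.

Let $g=\sum_{m\ge0}M^m\mathbf 1$. Then $\|g-\mathbf 1\|\le1/(4N)$, so $\frac12\le Lg\le\frac32$. Put $k=\Theta\,Lg$. We have
$$E_i[k]=g_i-(Mg)_i=1,$$
which is the marginal condition.

The function $Lg-g_i(x_i)$ does not depend on $x_i$ and is bounded by $3$. The identity $E_i[k]=1$ can be rewritten as
$$g_i=\frac{1-E_i[\Theta\,(Lg-g_i)]}{E_i[\Theta]} .$$
Thus $g_i\in C^1$ and $|\nabla g_i|\le C_N/a$. Since also $|\nabla\Theta|\le C_N\sqrt\Theta/a$, the gradient bound follows. ∎

The construction is explicit, so $k$ depends measurably on any parameters on which the $q_i$ depend measurably.

**Lemma 4.2.** *Let $(Y,S)$ and $(Y',S')$ be random vectors whose laws are at total variation distance at most $\tau>0$. Suppose $\mathbb E|S|^4,\ \mathbb E|S'|^4\le C_0$. Then*
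$$\|\mathbb E[S|Y]\|_2\le\|\mathbb E[S'|Y']\|_2+C\tau^{1/4},$$
*where $C$ depends only on $C_0$.*

*Proof.* Let $S_M=S\mathbf 1_{|S|\le M}$, so that $\|S-S_M\|_2\le\sqrt{C_0}/M$, and define $S'_M$ likewise. Write $\mathbb E[S_M|Y]=b(Y)$ with $|b|\le M$ everywhere. Then
$$\begin{aligned}\|b(Y)\|_2^2&=\mathbb E\big[2b(Y)\cdot S_M-|b(Y)|^2\big]\\&\le\mathbb E\big[2b(Y')\cdot S'_M-|b(Y')|^2\big]+CM^2\tau\\&\le\|\mathbb E[S_M'|Y']\|_2^2+CM^2\tau .\end{aligned}$$
Take square roots and choose $M=\tau^{-1/4}$. ∎

Fix an even probability density $\chi$ on $\mathbb R^d$ which is the fourth power of a function in $C_c^\infty(B_1)$. Then $\int|\nabla\log\chi|^4\chi<\infty$. Put $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$.

**Proposition 4.3.** *Let $Q\in\Pi(\rho)$, let $G$ be any probability measure on $\mathbb R^n$, and let $0<\ell\le1$. Put*
$$\tau=\|Q-G\|_{TV}+Q(\mathcal W_{5\ell})+\ell .$$
*There is a density $P\in\Pi(\rho)\cap W^{1,1}$ with the following properties, where $C$ depends only on $d,N,\rho,w$.*

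*(a) $Q$ and $P$ can be coupled so that each particle moves by at most $2\ell$.*

*(b) $\big|\int V\,dP-\int V\,dQ\big|\le C\ell^2$.*

*(c) $\sqrt{I(P)}\le\sqrt{I(G*\chi_\ell^{\otimes N})}+C\tau^{1/4}/\ell$.*

*(d) $\nabla(\mathbf 1_{\mathcal C}P)=\mathbf 1_{\mathcal C}\nabla P$ in the sense of distributions, for every chamber $\mathcal C$.*

*Proof.* Let $\rho_\ell=\rho*\chi_\ell$. When $\rho_\ell(z)>0$, define
$$q_z(y)=\frac{\rho(y)\chi_\ell(y-z)}{\rho_\ell(z)} .$$
This is a probability density with finite Fisher information, supported in $B(z,\ell)$.

Draw $X\sim Q$, and add independent noise of density $\chi_\ell^{\otimes N}$ to obtain $Z$. Call $Z$ *bad* if $Z\in\mathcal W_{3\ell}$. This has probability at most $\tau$. Given $X$ and $Z$, draw $Y$ with density
$$p_Z(Y)=k_Z(Y)\prod_iq_{z_i}(y_i).$$
Here $k_Z$ is given by Lemma 4.1 if $Z$ is bad, and $k_Z=1$ otherwise. In both cases $p_Z$ has marginals $q_{z_i}$ and vanishes near $\mathcal W_0$. Let $P=\mathbb E[p_Z]$ be the density of $Y$.

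Each $z_i$ has density $\rho_\ell$. Therefore
$$(y_i,z_i)\ \text{ has density }\ \rho(y)\chi_\ell(y-z).\tag{4.1}$$
It follows that $P\in\Pi(\rho)$, and (a) is clear.

**Proof of (b).** The marginals agree, so we may replace $V$ by $\tilde c\in C_b^2$. Since $\chi$ is even, $\mathbb E[\tilde c(Z)-\tilde c(X)]=O(\ell^2)$. With $b(z)=\int(y-z)q_z(y)\,dy$, Taylor's formula gives
$$\mathbb E[\tilde c(Y)-\tilde c(Z)]=\sum_i\mathbb E[\nabla_i\tilde c(Z)\cdot b(z_i)]+O(\ell^2).$$
Using evenness again,
$$\int|b|\rho_\ell=\int\Big|\int(y-z)\big(\rho(y)-\rho(z)\big)\chi_\ell(y-z)\,dy\Big|dz\le\ell^2\|\nabla\rho\|_1 .$$

**Proof of (d).** We have $\nabla p_Z=(A+\ell^{-1}S+D)\,p_Z$, where
$$A=\big(\nabla\log\rho(y_i)\big)_i,\qquad S=\Big((\nabla\log\chi)\big(\tfrac{y_i-z_i}\ell\big)\Big)_i,\qquad D=\nabla\log k_Z(Y).$$
By (4.1), $\mathbb E|A|^2=NI(\rho)$ and $\mathbb E|S|^4\le C$. The term $D$ vanishes unless $Z$ is bad. For bad $Z$, Lemma 4.1 gives
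$$\mathbb E\big[|D|^2\,\big|\,Z\big]\le C\sum_iI(q_{z_i})=C\,\mathbb E\big[|A+\ell^{-1}S|^2\,\big|\,Z\big].$$
By Cauchy–Schwarz, $\mathbb E|D|^2\le C+C\ell^{-2}\tau^{1/2}$.

In particular $\mathbb E\|\nabla p_Z\|_1<\infty$, so $P\in W^{1,1}$ and $\nabla P=\mathbb E[\nabla p_Z]$. Each $p_Z$ satisfies the identity in (d), because it vanishes near $\mathcal W_0$. Averaging proves (d).

**Proof of (c).** The same formula gives $\nabla\log P(Y)=\mathbb E[A+\ell^{-1}S+D\,|\,Y]$. Since $\ell\le\tau^{1/4}$, we get
$$\ell\sqrt{I(P)}\le\|\mathbb E[S|Y]\|_2+C\tau^{1/4}.\tag{4.2}$$

For comparison, draw $Z'\sim G*\chi_\ell^{\otimes N}$ and add independent noise of density $\chi_\ell^{\otimes N}$ to obtain $Y'$. Define $S'$ from $(Z',Y')$ by the formula for $S$. Then $\mathbb E|S'|^4\le C$ and
$$\|\mathbb E[S'|Y']\|_2^2=\ell^2I(G*\chi_\ell^{\otimes N}*\chi_\ell^{\otimes N})\le\ell^2I(G*\chi_\ell^{\otimes N}).\tag{4.3}$$

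The laws of $Z$ and $Z'$ differ by at most $\|Q-G\|_{TV}$, and $Z$ is bad with probability at most $\tau$. When $Z$ is not bad, both conditional laws are products, and their factors satisfy
$$\int\rho_\ell(z)\,\|q_z-\chi_\ell(\cdot-z)\|_1\,dz=\iint|\rho(y)-\rho_\ell(z)|\,\chi_\ell(y-z)\,dy\,dz\le2\ell\|\nabla\rho\|_1 .$$
So the laws of $(Z,Y)$ and $(Z',Y')$ differ by at most $C\tau$ in total variation. The same is then true of $(Y,S)$ and $(Y',S')$. Lemma 4.2, (4.2) and (4.3) give (c). ∎

## 5. The upper bound

**Proposition 5.1.** *For every symmetric optimal plan $\gamma$ there are admissible $\Psi_h$ with $|\Psi_h|^2\to\gamma$ and $\limsup_{h\to0}\mathcal E_h(\Psi_h)\le\Phi(\gamma)$.*

*Proof.* The particles are distinct $\gamma$-a.e. By Fubini's theorem we can therefore choose $\nu$ so that $\gamma(\mathcal W_0)=0$. Fix $\delta$, and let $\Gamma$ be as in §2.

**Step 1: finitely many oscillator profiles.** For $X\in\Gamma$, consider
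$$\tfrac12\|\nabla\phi\|^2+\tfrac12\int y\cdot H(X)y\;\phi^2dy$$
over real, even $\phi\in C_c^\infty(\mathbb R^n)$ with $\|\phi\|=1$. Its infimum is $\frac12\operatorname{tr}\Omega(X)$. Indeed, the lower bound is (3.1), and it is approached by truncating $\exp(-\frac12y\cdot(\Omega(X)+t)y)$ and letting $t\downarrow0$.

Since $H$ is continuous on the compact set $\Gamma$, there are a finite Borel partition $\Gamma=\Gamma_1\cup\dots\cup\Gamma_m$ and even probability densities $g_k=\phi_k^2$, supported in a common ball $B_R$, such that
$$\tfrac18I(g_k)+\tfrac12\int y\cdot H(X)y\;g_k(y)\,dy\le\tfrac12\operatorname{tr}\Omega(X)+\delta\qquad(X\in\Gamma_k).\tag{5.1}$$

Draw $X\sim\gamma$. If $X\in\Gamma_k$, draw $\zeta\sim g_k$ independently. If $X\notin\Gamma$, put $\zeta=0$. Let $G_h$ be the law of $X+\sqrt h\,\zeta$, and set $\ell=\delta^{1/4}\sqrt h$. By convexity of $I$ and $\gamma(\Gamma^c)\le N\delta$,
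$$h\,I(G_h*\chi_\ell^{\otimes N})\le\sum_k\gamma(\Gamma_k)I(g_k)+C\sqrt\delta .\tag{5.2}$$
Here and below, $C$ does not depend on $\delta$.

**Step 2: restoring the marginals.** The $i$-th marginal of $\gamma|_{\Gamma_k}$ has a density $\rho_{k,i}\le\rho$. If $X\in\Gamma_k$, let particle $i$ move from $x_i$ to $x_i+\sqrt h\,\zeta_i$ with probability
$$\min\Big\{1,\ \frac{\rho_{k,i}(x_i+\sqrt h\,\zeta_i)}{\rho_{k,i}(x_i)}\Big\},$$
and otherwise let it stay at $x_i$. The decisions are made with independent coins. If $X\notin\Gamma$, no particle moves. Write the resulting configuration as $X+\sqrt h\,\zeta'$, and let $Q_h$ be its law.

On $\{X\in\Gamma_k\}$, the proposed increment $\sqrt h\,\zeta_i$ is independent of $x_i$ and has an even density $g$. The mass moved from $x$ to $x'$ therefore has density
$$g(x'-x)\min\{\rho_{k,i}(x),\rho_{k,i}(x')\}.$$
This is symmetric in $x$ and $x'$, so each $\rho_{k,i}$ is preserved. Hence $Q_h\in\Pi(\rho)$.

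By continuity of translations in $L^1$,
$$\mathbb P(\zeta'\ne\zeta)\le\sum_{k,i}\ \sup_{|z|\le R\sqrt h}\|\rho_{k,i}(\cdot+z)-\rho_{k,i}\|_1\longrightarrow0 .$$
Thus $\|Q_h-G_h\|_{TV}\to0$. We also have
$$Q_h(\mathcal W_{5\ell})\le\gamma(\mathcal W_{5\ell+2R\sqrt h})\to0.$$

Now $V(X)=0$ almost surely, $|\zeta'|\le R$, and $H$ is bounded on $\Gamma$. So (2.1) gives
$$\frac1h\int V\,dQ_h\longrightarrow\frac12\sum_k\int_{\Gamma_k}\int y\cdot H(X)y\;g_k(y)\,dy\,d\gamma(X).\tag{5.3}$$

**Step 3: smoothing.** Apply Proposition 4.3 to $Q_h$, $G_h$ and $\ell$, and call the result $P_h$. For fixed $\delta$ we have $\tau\to0$, while $\sqrt h/\ell$ is constant. By (b), (c) and (5.1)–(5.3),
$$\limsup_{h\to0}\Big(\frac h8I(P_h)+\frac1h\int V\,dP_h\Big)\le\Phi(\gamma)+C\sqrt\delta .\tag{5.4}$$
By (a), $P_h\to\gamma$, and for small $h$ the density $P_h$ is supported where $c=\tilde c$. Replace $P_h$ by its symmetrization. This preserves these two facts, the marginals and property (d). By convexity it also preserves (5.4).

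**Step 4: the wave function.** By (d), $\mathbf 1_{\mathcal C}\sqrt{P_h}\in H^1(\mathbb R^n)$ for each chamber $\mathcal C$. Fix one chamber $\mathcal C$ and a unit vector $v\in\mathfrak h$, and set
$$\Psi_h=\sum_{\pi\in S_N}\mathbf 1_{\pi\mathcal C}\sqrt{P_h}\;U(\pi)v .$$
This function is admissible, with $|\Psi_h|^2=P_h$ and $\|\nabla\Psi_h\|^2=I(P_h)/4$. Equality holds in (2.2), so
$$\limsup_{h\to0}\mathcal E_h(\Psi_h)\le\Phi(\gamma)+C\sqrt\delta.$$
A diagonal argument with $\delta\to0$ completes the proof. ∎

**Proof of Theorems 1 and 2.** Symmetrizing an optimal plan does not change $\Phi$. Proposition 5.1 therefore gives
$$\limsup_{h\to0}\frac{F_h-F_0}h\le F_{\rm ZPO}<\infty.$$

Let $E_h(\Psi_h)=F_h+o(h)$. Every sequence $h\to0$ has a subsequence along which $|\Psi_h|^2\to\gamma$ and $\mathcal E_h(\Psi_h)\to\mathcal E$. By Proposition 3.1,
$$F_{\rm ZPO}\le\Phi(\gamma)\le\mathcal E\le F_{\rm ZPO}.$$
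This proves Theorem 1 and Theorem 2(b). Since $\mathcal E=\Phi(\gamma)$, the last assertion of Proposition 3.1 gives Theorem 2(c).

For $t>0$, the inequality $E_{th}(\Psi_h)\ge F_{th}$ and Theorem 1 give
$$(t^2-1)\,\frac h2\|\nabla\Psi_h\|^2\ge(t-1)F_{\rm ZPO}+o(1).$$
Let $h\to0$, and then let $t\to1$ from each side. This yields $\frac h2\|\nabla\Psi_h\|^2\to\frac12F_{\rm ZPO}$, which proves Theorem 2(a). ∎

## 6. The frequencies

In [8], the existence of smooth optimal maps is used to conclude that $d$ of the frequencies vanish. This conclusion holds without that assumption.

**Proposition 6.1.** *For every optimal $\gamma$, we have $\operatorname{rank}H\le d(N-1)$ $\gamma$-a.e.*

*Proof.* Let $E$ be the set of $X\in\mathcal A^N\cap\{V=0\}$ with $\dim\ker H(X)<d$. For $X\in E$, choose a rational matrix $A:\mathbb R^n\to\mathbb R^{d-1}$ that is injective on $\ker H(X)$.

By the Taylor expansion, every limiting direction of $\{V=0\}$ at $X$ lies in $\ker H(X)$. Hence there is an integer $j$ such that
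$$|X'-X|\le j\,|A(X'-X)|\qquad\text{whenever }V(X')=0,\ |X'-X|\le1/j.$$
Sort the points of $E$ by $(A,j)$, and cut each class into countably many pieces of diameter at most $1/j$. Each piece is a Lipschitz image of a subset of $\mathbb R^{d-1}$. So the projection of $E$ onto the first factor is Lebesgue-null, and $\gamma(E)=0$. ∎

**Two electrons.** Let $N=2$ and $w=1/|x|$. The optimal plan is unique and is given by a map $T$ [6], which satisfies $\nabla u(x)=\nabla w(x-T(x))$.

Put $A=D^2w(x-T(x))$, an invertible matrix. Then $T$ is approximately differentiable $\rho$-a.e., and $B:=A-D^2u(x)=A\,DT(x)$. The upper blocks of $H$ are $B$ and $-A$. Since $H\ge0$ and $A$ is invertible, $B$ is positive definite. Proposition 6.1 forces the Schur complement to vanish, so
$$H=\begin{pmatrix}B&-A\\-A&AB^{-1}A\end{pmatrix}=M^{\mathsf T}M,\qquad M=\big(B^{1/2},\,-B^{-1/2}A\big).$$
The nonzero eigenvalues of $H$ are those of $MM^{\mathsf T}$. Thus
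$$F_{\rm ZPO}=\frac12\int\operatorname{tr}\sqrt{B+B^{-1/2}A^2B^{-1/2}}\;\rho\,dx .$$

Suppose now that $\rho$ is radial, and let $\mu$ be the density of $|x|$. Then $T(x)=-f(|x|)\,x/|x|$, where $f$ is the decreasing map preserving $\mu$ [6, 14]. At radius $a$, the radial and tangential eigenvalues of $A$ are $2(a+f)^{-3}$ and $-(a+f)^{-3}$. Those of $DT$ are $|f'|$ and $-f/a$. We obtain the formula predicted in [8]:
$$F_{\rm ZPO}=\int e(a)\mu(a)\,da,\qquad e(a)=\tfrac12\omega_\parallel(a)+\tfrac{d-1}2\,\omega_\perp(a,f(a)),\tag{6.1}$$
where
$$\omega_\parallel^2=\frac{2}{(a+f)^3}\Big(|f'|+\frac1{|f'|}\Big),\qquad \omega_\perp^2(a,b)=\frac{1}{(a+b)^3}\Big(\frac ab+\frac ba\Big).$$

## 7. Proof of Theorem 3

We choose $\rho$ so that the optimal map jumps across a sphere on which $\rho>0$. The potential has a kink there. This creates a layer of width $h^{2/3}$ in which the energy per unit mass is at least of order $h^{2/3}$. The work is to recover the full zero-point energy outside the layer with a smaller error.

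Let $\phi$ be the probability density on $(0,1)$ proportional to $\exp(-\frac1t-\frac1{1-t})$. It is log-concave and symmetric. Let $\rho$ be the radial density for which $|x|$ has density
$$\mu(a)=\tfrac13\phi(a-1)+\tfrac23\phi(a-3).$$
Then $\sqrt\rho\in C_c^\infty$. The intervals $J_1=(1,2)$, $J_2=(3,\frac72)$ and $J_3=(\frac72,4)$ each have mass $\frac13$. The map $f$ is a decreasing diffeomorphism from $J_k$ onto $J_{4-k}$, and it jumps from $3$ to $2$ at $a=\frac72$. Put $f=\frac72$ on $[2,3]$.

Write $a=|x|$, $b=|y|$, $\hat x=x/a$, $\hat y=y/b$ and $v=\hat x+\hat y$. Below, $C$ and $\kappa$ denote positive constants depending only on $\rho$.

**Step 1: the radial potential.** On $[1,4]$, let $\bar u'(a)=-(a+f(a))^{-2}$, and put
$$W(a,b)=\frac1{a+b}-\bar u(a)-\bar u(b).$$
Then
$$\partial_aW=(a+f(a))^{-2}-(a+b)^{-2}.\tag{7.1}$$
The graph of $f$, completed by a vertical segment at the jump, is symmetric in $a$ and $b$. By (7.1) and symmetry, $W$ is constant along this graph and increases away from it in either variable. Normalize $\bar u$ so that $W=0$ on the graph. Then $W\ge0$ and $F_0=2\int\bar u\mu$.

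Let $\lambda=ab/(a+b)^3$. Since $|x-y|^2=(a+b)^2-ab|v|^2$, convexity gives $|x-y|^{-1}\ge(a+b)^{-1}+\frac12\lambda|v|^2$. Take an admissible $\Psi$ with $E_h(\Psi)\le F_h+h^2$, and put $\psi=|\Psi|$. Then
$$E_h(\Psi)-F_0\ge\int\frac{h^2}2|\nabla\psi|^2+\Big(W+\frac\lambda2|v|^2\Big)\psi^2 .\tag{7.2}$$
In particular, Theorem 1 gives $\int|v|^2\psi^2\le Ch$ for small $h$.

**Step 2: coordinates along the graph.** For $a\in J_k$, put
$$s(a)=3\int_{\inf J_k}^a\mu,\qquad L(a)=\log\frac{s}{1-s}.$$
Then $L(f(a))=-L(a)$ and $L'=3\mu/(s(1-s))$. Also $\frac14e^{-|L|}\le s(1-s)\le e^{-|L|}$. We claim that
$$\kappa\le L'\le Ce^{|L|},\qquad |L''|\le C(L')^2,\qquad L'\to\infty\ \text{ as }|L|\to\infty.\tag{7.3}$$

Near each of the endpoints $1,2,3,4$, log-concavity bounds the mass between $a$ and the endpoint by $\mu^2/|\mu'|$. So $L'\ge|\mu'|/\mu\to\infty$ there. Near $\frac72$, the function $\mu$ is smooth and positive. Together with $L''/L'=\mu'/\mu-(1-2s)L'$, these facts prove (7.3).

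Define the following functions of $a$:
$$\sigma=L(a),\quad \alpha=L'(a),\quad \beta=L'(f(a)),\quad g=\sqrt{\alpha^2+\beta^2},\quad D=\frac{2}{(a+f(a))^3\alpha\beta}.$$
Since $|f'|=\alpha/\beta$, we have $\omega_\parallel=g\sqrt D$. By (7.3), the logarithms of $\alpha,\beta,g,D$ are Lipschitz functions of $\sigma$ on each $J_k$. Moreover
$$g\le Ce^{|\sigma|},\qquad \kappa\le\omega_\parallel=o(e^{|\sigma|/2})\ \text{ as }|\sigma|\to\infty,\qquad \mu\,da\le e^{-|\sigma|}d\sigma.\tag{7.4}$$

For $a\in J_k$, put $r=L(a)+L(b)$ if $b\in J_{4-k}$, and $r=\infty$ otherwise. Let $\bar r=\min(|r|,1)$. Then $|b-f(a)|\le C\bar r$.

In the coordinates $(L(a),-L(b))$ on $J_k\times J_{4-k}$, the function $W$ and its gradient vanish on the diagonal. Its mixed derivative is $-2(a+b)^{-3}/(L'(a)L'(b))$. Integrating over the triangle between a point and the diagonal gives
$$W\ge\tfrac12Dr^2e^{-C|r|}.$$
Fix a large integer $m$, and let $\zeta(r)=r(1-|r|)_+^m$, with $\zeta(\infty)=0$. The last bound and the monotonicity of $W$ in $b$ give, for all $b$,
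$$W\ge\tfrac12D\,\zeta(r)^2,\qquad W\ge\kappa D\bar r^2 .\tag{7.5}$$

**Step 3: completing the square.** Fix a large $M$, and define $\Lambda$ and $\epsilon$ by
$$e^{-\Lambda}=Mh^{2/3},\qquad \epsilon(\sigma)=\min\{1,e^{\frac34(|\sigma|-\Lambda)}\}.$$
The constants $C$ and $\kappa$ do not depend on $M$. Consider the vector field $B=B^\parallel+B^\perp$, where
$$B^\parallel=(1-\epsilon)\,\zeta(r)\,\frac{\sqrt D}{g}\,(\alpha\hat x,\beta\hat y),\qquad B^\perp=\frac{\lambda}{\omega_\perp(a,b)}\nabla(\hat x\cdot\hat y),$$
and $B^\parallel$ is extended by zero. Both fields are Lipschitz near the support of $\psi$. The first is radial and the second is tangential, so they are orthogonal.

By (7.5), $\frac12|B^\parallel|^2\le(1-\epsilon)W$. The field $B^\parallel$ vanishes for $|\sigma|\ge\Lambda$. For $|\sigma|<\Lambda$, the Lipschitz bounds of Step 2 give
$$\begin{aligned}\operatorname{div}B^\parallel&=(1-\epsilon)\zeta'(r)\frac{\sqrt D}g\big(\alpha^2+\beta L'(b)\big)+O(\omega_\parallel|\zeta|)\\&=(1-\epsilon)\omega_\parallel+O(\omega_\parallel\bar r).\end{aligned}$$
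Here we used $|\zeta|\le\bar r$, $|\zeta'-1|\le C\bar r$, and $L'(b)=\beta(1+O(\bar r))$ for $|r|\le1$.

For the tangential field we have $\omega_\perp^2=\lambda(a^{-2}+b^{-2})$ and
$$|\nabla(\hat x\cdot\hat y)|^2\le(a^{-2}+b^{-2})|v|^2,\qquad \Delta(\hat x\cdot\hat y)=-(d-1)(a^{-2}+b^{-2})\,\hat x\cdot\hat y.$$
Hence $|B^\perp|^2\le\lambda|v|^2$ and
$$\operatorname{div}B^\perp=(d-1)\,\omega_\perp(a,b)\big(1-\tfrac12|v|^2\big)=(d-1)\,\omega_\perp(a,f(a))+O(\bar r+|v|^2).$$

After integration by parts, the right side of (7.2) equals $\int\frac12|h\nabla\psi+B\psi|^2+\mathcal V\psi^2$, where
$$\begin{aligned}\mathcal V&=W+\tfrac\lambda2|v|^2-\tfrac12|B|^2+\tfrac h2\operatorname{div}B\\&\ge h\,e(a)+\epsilon W-Ch\,\omega_\parallel\bar r\,\mathbf 1_{|\sigma|<\Lambda}-Ch\,\epsilon\,\omega_\parallel-Ch|v|^2 .\end{aligned}$$
By (7.5) and Young's inequality, $\epsilon W-Ch\,\omega_\parallel\bar r\ge-Ch^2g^2/\epsilon$. Therefore
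$$\mathcal V\ge h\,e(a)+W\mathbf 1_{|\sigma|\ge\Lambda}-Ch^2\frac{g^2}\epsilon\mathbf 1_{|\sigma|<\Lambda}-Ch\,\epsilon\,\omega_\parallel-Ch|v|^2.\tag{7.6}$$

Now integrate (7.6) against $\psi^2$, under which $a$ has density $\mu$. By (6.1), the first term gives $hF_{\rm ZPO}$. The last term gives $O(h^2)$. By (7.4), for fixed $M$,
$$h^2\int_{|\sigma|<\Lambda}\frac{g^2}{\epsilon}\,\mu\le Ch^2e^{\Lambda}=\frac CM h^{4/3},\qquad h\int\epsilon\,\omega_\parallel\,\mu=h\cdot o(e^{-\Lambda/2})=o(h^{4/3}).$$

**Step 4: the layer.** Let $\mathcal S=\{|a-\frac72|<h^{2/3}\}$. On $\mathcal S$ we have $e^{-|\sigma|}\le Ch^{2/3}$. So for large $M$ we have $|\sigma|\ge\Lambda$ on $\mathcal S$, and $B$ has no radial component there. Step 3 then gives
$$E_h(\Psi)-F_0-hF_{\rm ZPO}\ge\int_{\mathcal S}\Big(\frac{h^2}2|\partial_a\psi|^2+W\psi^2\Big)-\Big(\frac CM+o(1)\Big)h^{4/3}.\tag{7.7}$$

On the support of $\psi$, either $b\ge3$ or $b\le2$. By (7.1) and the jump of $f$, on $\mathcal S$ we have
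$$W\ge\kappa\,(a-\tfrac72)_+\ \text{ if }b\ge3,\qquad W\ge\kappa\,(\tfrac72-a)_+\ \text{ if }b\le2.$$
The operator $-\frac12\partial_t^2+\kappa t_+$ on $(-1,1)$, with Neumann conditions, has a strictly positive lowest eigenvalue. Apply this for fixed $y$ and $\hat x$, with $a-\frac72=\pm h^{2/3}t$. The Jacobian $a^{d-1}$ is bounded above and below, so the integral in (7.7) is at least
$$\kappa h^{2/3}\int_{\mathcal S}\psi^2=\kappa h^{2/3}\int_{|a-7/2|<h^{2/3}}\mu\ \ge\ \kappa' h^{4/3}.$$
Here $\kappa'>0$ does not depend on $M$, because $\mu(\frac72)>0$. Choose $M$ so that $C/M<\kappa'/2$ in (7.7). Since $F_h\ge E_h(\Psi)-h^2$, Theorem 3 follows. ∎

## References

1. U. Bindini, L. De Pascale, *Optimal transport with Coulomb cost and the semiclassical limit of density functional theory*, J. Éc. polytech. Math. 4 (2017).
2. G. Buttazzo, T. Champion, L. De Pascale, *Continuity and estimates for multimarginal optimal transportation problems with singular costs*, Appl. Math. Optim. 78 (2018).
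3. G. Buttazzo, L. De Pascale, P. Gori-Giorgi, *Optimal-transport formulation of electronic density-functional theory*, Phys. Rev. A 85 (2012).
4. M. Colombo, S. Di Marino, F. Stra, *Continuity of multimarginal optimal transport with repulsive cost*, SIAM J. Math. Anal. 51 (2019).
5. M. Colombo, S. Di Marino, F. Stra, *First order expansion in the semiclassical limit of the Levy–Lieb functional*, arXiv:2106.06282.
6. C. Cotar, G. Friesecke, C. Klüppelberg, *Density functional theory and optimal transportation with Coulomb cost*, Comm. Pure Appl. Math. 66 (2013).
7. C. Cotar, G. Friesecke, C. Klüppelberg, *Smoothing of transport plans with fixed marginals and rigorous semiclassical limit of the Hohenberg–Kohn functional*, Arch. Ration. Mech. Anal. 228 (2018).
8. P. Gori-Giorgi, G. Vignale, M. Seidl, *Electronic zero-point oscillations in the strong-interaction limit of density functional theory*, J. Chem. Theory Comput. 5 (2009), 743–753.
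9. H. G. Kellerer, *Duality theorems for marginal problems*, Z. Wahrsch. Verw. Gebiete 67 (1984).
10. M. Lewin, *Semi-classical limit of the Levy–Lieb functional in Density Functional Theory*, C. R. Math. Acad. Sci. Paris 356 (2018).
11. N. Metropolis, A. Rosenbluth, M. Rosenbluth, A. Teller, E. Teller, *Equation of state calculations by fast computing machines*, J. Chem. Phys. 21 (1953).
12. L. Nenna, B. Pass, P. Pegon, L. Tocquec, *First-order Γ-expansion for entropic optimal transport with non-degenerate costs*, arXiv:2610.10257.
13. OpenAI, *A counterexample to the Monge ansatz for the three-marginal Coulomb cost*, preprint (2026), github.com/openai/math.
14. B. Pass, *Remarks on the semi-classical Hohenberg–Kohn functional*, Nonlinearity 26 (2013).
15. M. Seidl, *Strong-interaction limit of density-functional theory*, Phys. Rev. A 60 (1999).
16. B. Simon, *Semiclassical analysis of low lying eigenvalues I*, Ann. Inst. H. Poincaré Sect. A 38 (1983).
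17. C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
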